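\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\oMc}{\overline{\mathcal{M}}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\Conf}{Conf}
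\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\MTSO}{MTSO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A Madsen--Weiss Theorem for Brill--Noether Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $r\ge 1$, we show that the moduli of unobstructed nondegenerate maps from smooth curves to $\Pb^r$ has the integral homology of $\Omega^\infty_0(\MTSO(2)\wedge\Pb^r_+)$ in a range which grows linearly with the minimum of the genus and the Brill--Noether number. No faster growth is possible, and the degree of the maps may be smaller than the genus. In homological degrees at most $2r-6$, the same description holds for embedded curves.
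\end{abstract}

\maketitle

\section{Introduction}

\begin{definition}
Let $g\ge 2$ and $r\ge 1$. A \emph{regular curve} of genus $g$ and degree $d$ in $\Pb^r$ is a degree $d$ map $f\colon C\to\Pb^r$ from a smooth, connected, complex projective curve of genus $g$, such that $f(C)$ lies in no hyperplane and
\[
H^1(C,f^*T_{\Pb^r})=0.
\]
We write $\Rc^r_{g,d}$ for the moduli stack of regular curves. We write $\Hc^r_{g,d}\subset\Rc^r_{g,d}$ for the locus where $f$ is an embedding, which is an open subscheme of the Hilbert scheme of $\Pb^r$.
\end{definition}

By the Brill--Noether and Gieseker--Petri theorems \cite{ACGH,Gie}, the stack $\Rc^r_{g,d}$ is non-empty exactly when
\[
\rho:=g-(r+1)(g-d+r)\ge 0.
\]
It contains every nondegenerate map from a general curve, and it is precisely the locus along which the stack of all nondegenerate maps is smooth over $\Mc_g$.

If we remember only that $f$ is a continuous map from an oriented surface, the Pontryagin--Thom construction gives a map
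\[
\alpha\colon\Rc^r_{g,d}\to\Omega^\infty_0(\MTSO(2)\wedge\Pb^r_+),
\]
whose target depends on neither $g$ nor $d$ (see Section \ref{sec:stable}). We determine, up to a factor depending only on $r$, how far $\alpha$ is a homology equivalence. The estimate uses a variant of the Brill--Noether number,
\begin{equation}\label{eq:nu}
\nu:=\min_{1\le j\le r+1}\big(g-j(g-d+2r+1-j)\big).
\end{equation}
This equals $\rho$ when $d\le g$, and it always satisfies $\min(\rho,g-r^2)\le\nu\le\rho$. Let $\pi$ denote the universal curve over $\Rc^r_{g,d}$, and put $\kappa_{i,j}:=\pi_*\big(c_1(\omega_\pi)^i\,c_1(f^*\Oc(1))^j\big)$.

\begin{theorem}\label{thm:main}
Suppose that $\rho\ge 0$.
\begin{enumerate}
\item Let $a\ge 1$ be an integer with $g\ge 3a+2$ and $\nu\ge(14r+20)a$. Then $\alpha$ is an isomorphism on integral homology in degrees at most $2a$. In these degrees,
\[
H^*(\Rc^r_{g,d};\Qb)\cong\Qb[\kappa_{i,j}\mid i\ge 0,\ 0\le j\le r,\ i+j\ge 2].
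\]
\item Under the same hypotheses, the restriction of $\alpha$ to $\Hc^r_{g,d}$ is an isomorphism on integral homology in degrees at most $\min(2a,2r-6)$.
\item For all $g$, $r$ and $d$, the map $\alpha$ fails to be injective on rational cohomology in degree $2\min(g,\rho)+2$.
\end{enumerate}
In particular, for fixed $r$ and any sequence of pairs $(g,d)$, the maps $\alpha$ are homology equivalences in a range tending to infinity if and only if $g\to\infty$ and $\rho\to\infty$.
\end{theorem}

Raising $d$ by one raises $\rho$ by $r+1$. So, for fixed $r$ and $i$ and large $g$, the theorem computes $H_i(\Rc^r_{g,d};\Zb)$ for every $d$ for which the stack is non-empty, apart from the first few. The number of exceptions is $O(i)$, independently of $g$. We have not tried to optimize the constants, and we say nothing about the homology of $\Hc^r_{g,d}$ above degree $2r-6$.

Kondo, Siegel and Wolfson \cite{KSW} proposed moduli of projectively embedded curves as an algebraic counterpart of the spaces of embedded surfaces behind the Madsen--Weiss theorem \cite{MW}. Theorem \ref{thm:main} says when curves in projective space really do have the topology that this analogy predicts. Its topological model is due to Cohen--Madsen \cite{CM} and Randal-Williams \cite{RW}, and was applied to the universal Picard variety in \cite{ERW}.

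For a fixed curve, Segal \cite{Seg} compared holomorphic and continuous maps to $\Pb^r$ in homological degrees below $(d-2g)(2r-1)$; see also \cite{KM,Aum}. A version over $\Mc_g$ in the same range was announced by Ayala \cite{Aya}, who has since pointed out a gap in the argument. These comparisons are vacuous for $d\le 2g$, whereas regular curves exist as soon as $d\ge\frac{r}{r+1}g+r$. For $d<g+r$ every linear series involved is special, and the moduli space is no longer an open subset of a vector bundle over the Picard stack.

Our proof has three ingredients. The first is a Lefschetz theorem for varieties of linear series, obtained by the method of Fulton--Lazarsfeld \cite{FL} and Debarre \cite{Deb} (cf.\ \cite{FF}). The second is an inclusion--exclusion argument for base points in the style of Vassiliev \cite{Vas}; related arguments appear in \cite{Aum,DT,Tos}. Together, these extend Segal's theorem to special linear series on a general curve (Corollary \ref{cor:segal}). A statement about the general curve does not control homology over $\Mc_g$. The third ingredient, Theorem \ref{thm:petri}, therefore shows that Petri's condition holds outside high codimension, both in the curve and in the linear series. It uses degeneration to reducible curves, as Eisenbud--Harris \cite{EH} and Edidin \cite{Edi} did for loci of codimension one and two.

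\section{Preliminaries on Linear Series}

Throughout, $n:=r+1$. We write $\rho(g,d)$ and $\nu(g,d)$ when the genus or degree varies. The empty set has dimension $-\infty$.

The term $j=n$ in \eqref{eq:nu} is $\rho$. The $j$-th term exceeds it by $(n-j)(g-d+r-j)$, so $\nu=\rho$ for $d\le g$. For $d>g$, the $j$-th term is at least $g-j(2r-j)\ge g-r^2$. For $k,h\ge 0$, the definitions also give
\begin{equation}\label{eq:shift}
\begin{aligned}
\rho(g,d-k)&=\rho-kn, &\qquad \nu(g,d-k)&\ge\nu-kn,\\
\rho(g-h,d)&=\rho+rh, & \nu(g-h,d)&\ge\nu.
\end{aligned}
\end{equation}

\begin{definition}
Let $C$ be a smooth curve with canonical bundle $K$. Let $G^r_d(C)$ be the scheme of pairs $(L,V)$, where $L\in\Pic^d(C)$ and $V\subset H^0(L)$ has dimension $n$. For an effective divisor $D$, let $P_d(C,D)\subset G^r_d(C)$ be the closed set on which the multiplication map
\[
V\otimes H^0(K(D)\otimes L^{-1})\to H^0(K(D))
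\]
has a non-zero kernel. A series outside $P_d(C,0)$ is \emph{regular}. The curve $C$ is \emph{Petri} if all of its linear series are regular.
\end{definition}

A general curve is Petri \cite{Gie}. If $V$ has no base points and defines a map $f$, then the Euler sequence identifies the kernel above with $H^1(f^*T_{\Pb^r}(-D))^\vee$. Our two uses of the word ``regular'' therefore agree. Adding base points to a regular series keeps it regular, since this only shrinks $H^0(K\otimes L^{-1})$.

Let $Q_d(C)$ be the moduli space of pairs $(L,s)$, where $s\in H^0(L)^{\oplus n}$ has linearly independent entries. It is a principal $\PGL_n$-bundle over $G^r_d(C)$. Because such pairs have no automorphisms, $C\times Q_d(C)$ carries a universal line bundle with a universal $n$-tuple of sections.

For a family $\Cc\to B$ of smooth curves over a complex manifold, there are relative versions $G^r_d(\Cc/B)$ and $Q_d(\Cc/B)$. The first is proper over $B$. Locally, it is the zero locus of a section of a vector bundle on a manifold smooth over $B$, and its expected relative dimension is $\rho$. It is smooth over $B$ of this relative dimension at every regular series \cite[IV.3--4]{ACGH}.

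Until Section \ref{sec:stable}, unless we say otherwise, coefficients lie in an arbitrary field $\Fb$, and local systems have finite rank over $\Fb$. Relative homology of a map is defined using its mapping cylinder.

\begin{definition}
A map $X\to Y$ is \emph{$N$-acyclic} if $H_i(Y,X;\Ac)=0$ for all $i\le N$ and all local systems $\Ac$ on $Y$.
\end{definition}

One may equally use cohomology in this definition. The exact sequence of a triple and the Serre spectral sequence give the following.
\begin{enumerate}
\item[(A)] A composite of $N$-acyclic maps is $N$-acyclic. If a composite $X\to X'\to Y$ is $N$-acyclic and $X'\to Y$ is $(N+1)$-acyclic, then $H_i(X',X;\Ac)=0$ for $i\le N$ and all $\Ac$ pulled back from $Y$.
\item[(B)] The pullback of an $N$-acyclic map along a fibration is $N$-acyclic if the fiber has the homotopy type of a finite complex. If the fiber only has finitely generated homology groups, the vanishing still holds with constant coefficients.
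\end{enumerate}

\begin{lemma}\label{lemma:depth}
Let $W$ be an analytic space which is a local complete intersection of pure dimension $m$. Let $A\subset W$ be a closed analytic subset of dimension at most $m-c$. Then $W\setminus A\to W$ is $(c-1)$-acyclic.
\end{lemma}
\begin{proof}
For a local system $\Ac$, the complex $\Ac[m]$ is perverse \cite[Theorem 5.1.20]{Dim}. If $\iota$ is the inclusion of $A$, then $\iota^!\Ac[m]$ lies in perverse degrees $\ge 0$, and hence in ordinary degrees $\ge-\dim A$. So $H^i(W,W\setminus A;\Ac)=H^i(A;\iota^!\Ac)$ vanishes for $i<c$.
\end{proof}

The heart of the next proof is the argument of \cite{FL,Deb}. We give it in full because we need local coefficients and all values of $d$.

\begin{proposition}\label{prop:lefschetz}
For every smooth curve $C$ of genus $g$, the map
\[
Q_d(C)\to\Map_d(C,\Pb^\infty)
\]
which classifies the universal line bundle is $\nu$-acyclic. Here $\Map_d$ denotes continuous maps of degree $d$.
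\end{proposition}
\begin{proof}
Put $J=\Pic^d(C)$. Let $\Lc$ be a Poincar\'e bundle on $C\times J$ which is trivial along one point of $C$, and let $D$ be a reduced divisor of large degree $m$. Pushing $\Lc(D)\to\Lc(D)|_D$ forward to $J$ gives a map $\varphi\colon E\to F$ of vector bundles, of ranks $e=d+m+1-g$ and $m$. The bundle $\Hom(E,F)$ is ample \cite[VII.2]{ACGH}. In the bundle $\Gr$ of $n$-planes $S\subset E_x$, the locus $\varphi|_S=0$ is $G:=G^r_d(C)$.

We first show that $G\to\Gr$ is $\nu$-acyclic. Define
\begin{align*}
T&=\{(x,S,\psi)\mid (x,S)\in\Gr,\ \psi\in\Hom(F_x,S),\ \tr(\varphi\psi)=1\},\\
A&=\{(x,\psi)\mid x\in J,\ \psi\in\Hom(F_x,E_x),\ \tr(\varphi\psi)=1\}.
\end{align*}
Then $T$ is a bundle of affine spaces over $\Gr\setminus G$. The variety $A$ is the complement of an ample divisor in the bundle of lines in $\Hom(F,E)$, so it is affine. The map $p\colon T\to A$ is proper. Its fiber over a point where $\psi$ has rank $j\le n$ is a Grassmannian of dimension $(n-j)(e-n)$. The locus in $A$ where $\psi$ has rank at most $j$ has dimension at most $g+j(e+m-j)-1$.

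A constructible sheaf on an affine variety has no cohomology above the dimension of its support \cite[Theorem 3.1.13]{Laz}. We apply this to the sheaves $R^qp_*\Ac$, and find that $H^k(\Gr\setminus G;\Ac)=0$ for
\[
k>\max_{1\le j\le n}\big(g+j(e+m-j)-1+2(n-j)(e-n)\big).
\]
By duality, $H_i(\Gr,G;\Ac)\cong H^{2g+2n(e-n)-i}(\Gr\setminus G;\Ac)$. This group therefore vanishes for
\[
i\le\min_{1\le j\le n}\big(g-j(m-e+2n-j)\big)=\nu.
\]

Now let $\Fr\to\Gr$ be the bundle of projective frames of $S$. By (B), the inclusion $Q_d(C)\to\Fr$ is $\nu$-acyclic. The space $\Fr$ is open in the bundle of lines $\Pb(E^{\oplus n})$, with complement of codimension $e-n+1$. The universal line bundle is the restriction of $\Lc\otimes\Oc(1)$, whose classifying map $\Pb(E^{\oplus n})\to\Map_d(C,\Pb^\infty)$ is an isomorphism on $\pi_1=H^1(C;\Zb)$ and on $\pi_2=\Zb$. Neither space has any other homotopy groups below degree $2ne-1$. So $\Fr\to\Map_d(C,\Pb^\infty)$ is $\nu$-connected for large $m$.
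\end{proof}

For an effective divisor $D$ of degree $k$, adding $D$ as a base divisor embeds $Q_{d-k}(C)$ in $Q_d(C)$. Twisting by $\Oc(D)$ is a homotopy equivalence $\Map_{d-k}(C,\Pb^\infty)\simeq\Map_d(C,\Pb^\infty)$. Hence, by \eqref{eq:shift},
\begin{equation}\label{eq:twist}
Q_{d-k}(C)\to Q_d(C)\to\Map_d(C,\Pb^\infty)\quad\text{is $(\nu-kn)$-acyclic.}
\end{equation}

\begin{corollary}\label{cor:basediv}
For $k\ge 1$, we have $H_i\big(G^r_d(C),G^r_{d-k}(C)+D\big)=0$ for $i\le\nu-kn$.
\end{corollary}
\begin{proof}
By (A) and \eqref{eq:twist}, this holds for the pair $(Q_d(C),Q_{d-k}(C))$. Since $\PGL_n$ is connected, the first non-zero relative homology groups of the two pairs agree.
\end{proof}

\section{Removing Base Points}

\begin{definition}
Let $\Bad_d(C)\subset G^r_d(C)$ be the set of series which are not regular once their base divisor has been removed. Equivalently,
\begin{equation}\label{eq:bad}
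\Bad_d(C)=\bigcup_{k=0}^d\big(P_{d-k}(C,0)+\Sym^kC\big).
\end{equation}
\end{definition}

By \eqref{eq:bad}, this set is closed, also in families. For a family $\Cc\to B$, let $\Rc(\Cc/B)$ be the space of regular maps of degree $d$ from the fibers to $\Pb^r$. Let $\Map_d(\Cc/B,\Pb^r)\to B$ be the bundle of continuous maps of degree $d$ from the fibers. This section establishes the following comparison.

\begin{theorem}[Holomorphic and Continuous Maps]\label{thm:compare}
Let $\Cc\to B$ be a family of smooth curves of genus $g$ over a connected complex manifold. Let $c$ be an integer such that $\dim\Bad_d(\Cc_b)\le\rho-c$ for all $b\in B$. Put $N=\min(c-1,\nu)$ if $r\ge 2$, and $N=\min(c-1,\lfloor\nu/2\rfloor)$ if $r=1$. Then
\[
H_i\big(\Map_d(\Cc/B,\Pb^r),\Rc(\Cc/B)\big)=0\qquad\text{for }i\le N.
\]
\end{theorem}

\begin{proof}
We prove a general lemma about nowhere vanishing sections, verify its hypotheses for the universal linear series, and then identify the resulting space.

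\subsubsection*{1. Nowhere Vanishing Sections}
Let $\Sigma\to M$ be a smooth bundle of closed oriented surfaces over an oriented manifold. Let $s$ be a smooth section of a complex vector bundle $E\to\Sigma$ of rank $r+1$. Write $\Conf_k(\Sigma/M)$ for the space of $k$-element subsets $S$ of the fibers, and $\sgn$ for its sign local system. The section $s$ induces a section of the bundle on $\Conf_k(\Sigma/M)$ with fibers $\bigoplus_{p\in S}E_p$. Let $Z_k(M)$ be its zero set. We call $s$ \emph{multitransverse} if all of these induced sections are transverse to zero.

Let $M^0\subset M$ be the set of $x$ such that $s$ has no zero on $\Sigma_x$. It maps to the space $\Gamma$ of pairs $(x,t)$, where $x\in M$ and $t$ is any continuous nowhere vanishing section of $E|_{\Sigma_x}$.

\begin{lemma}\label{lemma:sieve}
Suppose that $s$ is multitransverse, and that
\[
H_i(\Conf_k(\Sigma/M),Z_k(M);\sgn)=0\qquad\text{for all }k\ge 1\text{ and }i\le N-k(2r-1).
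\]
Then $H_i(\Gamma,M^0)=0$ for $i\le N$.
\end{lemma}
\begin{proof}
We enlarge the family. Choose smooth sections $w_1,w_2,\ldots$ of $E$ such that, for each $j$, the section $s+\sum_{l\le j}\tau_lw_l$ over $M_j:=M\times\Rb^j$ is multitransverse. Given $w_1,\ldots,w_{j-1}$, this condition is automatic along $\tau_j=0$. Along $\tau_j\ne 0$, it holds for a residual set of $w_j$ by parametric transversality. We may therefore take the sequence $(w_j)$ to be dense in the separable Fr\'echet space of all smooth sections. This has two consequences.

First, we have
\begin{equation}\label{eq:colim1}
\varinjlim_j H_*(Z_k(M_j);\sgn)\cong H_*(\Conf_k(\Sigma/M);\sgn).
\end{equation}
Indeed, the open sets of configurations $S$ at which $w_1,\ldots,w_j$ span $\bigoplus_{p\in S}E_p$ over $\Rb$ exhaust $\Conf_k(\Sigma/M)$. Over the $j$-th of these sets, $Z_k(M_j)$ is a bundle of affine spaces. Every compact subset of any $Z_k(M_{j'})$ lies in one of these bundles.

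Second, we have
\begin{equation}\label{eq:colim2}
\varinjlim_j H_*(M_j^0)\cong H_*(\Gamma).
\end{equation}
To see this, let $y\mapsto(x_y,t_y)$ be a map from a disc to $\Gamma$, with a lift of its boundary to some $M^0_j$. Fix a metric on $E$. The set of $\tau\in\Rb^\infty$ for which
\[
\Big|s+\sum\tau_lw_l-t_y\Big|<|t_y|\quad\text{on }\Sigma_{x_y}
\]
is convex and non-empty, and the inequality persists for nearby $y$. A partition of unity gives a continuous choice of $\tau$ in some $\Rb^{j'}$ which extends the given lift. Linear interpolation then deforms the disc, relative to its boundary, to one which lifts to $M^0_{j'}$.

Now fix $j$. The manifold $Z_k(M_j)$ is oriented, of dimension $\dim M_j-2kr$. It is empty for large $k$, so the projections $q_k\colon Z_k(M_j)\to M_j$ have finite fibers. Moreover, $q_1$ is proper. The natural map $q_{k!}\sgn\to\bigwedge^k q_{1*}\Fb$ is an isomorphism, as one checks on stalks. If $\iota$ denotes the inclusion of $M_j^0$, then wedging with the section $1$ of $q_{1*}\Fb$ gives a finite complex of sheaves
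\begin{equation}\label{eq:koszul}
0\to\iota_!\Fb\to\Fb\to q_{1!}\sgn\to q_{2!}\sgn\to\cdots.
\end{equation}
This complex is exact, because its stalk at a point outside $M_j^0$ is the Koszul complex of a non-zero vector. Taking compactly supported cohomology and applying Poincar\'e duality, we obtain a spectral sequence converging to $H_*(M_j^0)$. Its terms in total degree $i$ are the groups $H_{i-k(2r-1)}(Z_k(M_j);\sgn)$ for $k\ge 0$, where $Z_0(M_j)=M_j$.

These spectral sequences are compatible as $j$ grows. Indeed, \eqref{eq:koszul} for $M_{j+1}$ restricts to \eqref{eq:koszul} for $M_j$. For any complex of sheaves $F$ on $M_{j+1}$, the half-space $\tau_{j+1}\ge 0$ gives a natural map
\[
R\Gamma_c(M_j;F)[-1]\to R\Gamma_c(M_j\times\Rb_{>0};F)\to R\Gamma_c(M_{j+1};F).
\]
The function $\tau_{j+1}$ cuts out $Z_k(M_j)\subset Z_k(M_{j+1})$ and $M_j^0\subset M^0_{j+1}$ transversally. So, on the terms of \eqref{eq:koszul}, this map is Poincar\'e dual, up to sign, to the maps induced by these inclusions.

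Passing to cones and then to the colimit, \eqref{eq:colim1} and \eqref{eq:colim2} give a spectral sequence converging to $H_*(\Gamma,M^0)$. Its terms in total degree $i$ are
\[
H_{i-k(2r-1)}(\Conf_k(\Sigma/M),Z_k(M);\sgn),\qquad k\ge 1.
\]
They vanish for $i\le N$.
\end{proof}

\subsubsection*{2. Verifying the Hypotheses}
Put $Q=Q_d(\Cc/B)$, and let $m=\dim B+\rho+n^2-1$ be its expected dimension. Let $M\subset Q$ be the complement of the preimage of the sets $\Bad_d(\Cc_b)$. Then $M$ is a complex manifold of dimension $m$, and $\dim(Q\setminus M)\le m-c$. We take $\Sigma=\Cc\times_BM$, we take $E$ to be the sum of $n$ copies of the universal line bundle, and we take $s$ to be the universal section. With these choices, $M^0=\Rc(\Cc/B)$.

Write $T_k=\Conf_k(\Cc/B)$. The zero scheme of the universal section in $Q\times_BT_k$ is
\[
Z_k(Q)=Q_{d-k}(\Cc/B)\times_BT_k.
\]
If a point of $M$ vanishes on $S$, then the series obtained by removing $S$ is regular. So $Z_k(M)$ is smooth of the expected dimension $m-kr$, and $s$ is multitransverse.

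The complement $Z_k(Q)\setminus Z_k(M)$ maps to $Q\setminus M$ with finite fibers, so it has dimension at most $m-c$. If $c>kr$, it follows that $Z_k(Q)$ has the expected dimension $m-kr$ everywhere, and so is a local complete intersection. By Lemma \ref{lemma:depth}, the inclusion $Z_k(M)\to Z_k(Q)$ is $(c-kr-1)$-acyclic. For $c\le kr$, this last statement is vacuous.

Let $\Pc=\Map_d(\Cc/B,\Pb^\infty)$, and let $Q\to\Pc$ classify the universal line bundle. By \eqref{eq:twist}, the map $Z_k(Q)\to\Pc\times_BT_k$ is $(\nu-kn)$-acyclic on each fiber over $T_k$. For both spaces, the higher direct images on $T_k$ of a local system have the cohomology groups of the fibers as their stalks. For the target, this holds because it is a fiber bundle. For the source, it holds because it is a fiber bundle over a space which is proper over $T_k$. By the Leray spectral sequence, the map itself is $(\nu-kn)$-acyclic. Altogether,
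\[
Z_k(M)\to\Pc\times_BT_k\quad\text{is $N_k$-acyclic, where }N_k:=\min(\nu-kn,\ c-1-kr).
\]

The case $k=0$ says that $M\to\Pc$ is $N_0$-acyclic. By (B), the same is true of $\Conf_k(\Sigma/M)\to\Pc\times_BT_k$. For $k\ge 1$ we have $N_k<N_0$, so (A) gives
\[
H_i(\Conf_k(\Sigma/M),Z_k(M);\sgn)=0\qquad\text{for }i\le N_k.
\]
If $r\ge 2$, then $n\le 2r-1$, and hence $N_k\ge N-k(2r-1)$. If $r=1$, only the values $k\le N$ impose a condition, and for these $N_k\ge N-k$ because $\nu\ge 2N$. Lemma \ref{lemma:sieve} now shows that $H_i(\Gamma,\Rc(\Cc/B))=0$ for $i\le N$.

\subsubsection*{3. Identifying the Mapping Space}
Let $W$ be the complement of the zero section in $\Oc(1)^{\oplus n}\to\Pb^\infty$. The map $W\to\Pb^r$ sending $(t_0,\ldots,t_r)$ to $[t_0:\cdots:t_r]$ is a fiber bundle with contractible fiber. Therefore
\[
\Map_d(\Cc/B,W)\simeq\Map_d(\Cc/B,\Pb^r).
\]
The space $\Gamma$ is the pullback of the fibration $\Map_d(\Cc/B,W)\to\Pc$ along $M\to\Pc$. The composite $\Rc(\Cc/B)\to\Gamma\to\Map_d(\Cc/B,\Pb^r)$ is the inclusion.

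The fiber of this fibration is equivalent to the space of sections of an $S^{2r+1}$-bundle over a surface. Restriction to the $1$-skeleton fibers it over $S^{2r+1}\times(\Omega S^{2r+1})^{2g}$ with fiber $\Omega^2S^{2r+1}$, so its homology groups are finitely generated. Since $M\to\Pc$ is $N$-acyclic, (B) gives $H_i(\Map_d(\Cc/B,\Pb^r),\Gamma)=0$ for $i\le N$. Together with Step 2, this proves Theorem \ref{thm:compare}.
\end{proof}

For a single Petri curve, $\Bad_d(C)$ is empty and $c$ is arbitrary. The spaces involved have finitely generated homology groups (for the mapping space, by Step 3), so we may pass from all fields to $\Zb$.

\begin{corollary}\label{cor:segal}
Let $C$ be a Petri curve and let $r\ge 2$. The inclusion of the space of nondegenerate holomorphic maps of degree $d$ into $\Map_d(C,\Pb^r)$ is an isomorphism on integral homology in degrees below $\nu$, and a surjection in degree $\nu$. For $r=1$, the same holds with $\lfloor\nu/2\rfloor$ in place of $\nu$.
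\end{corollary}

\section{Petri's Condition in High Codimension}

\begin{definition}
For $e\ge 0$, let $P^e_d(C)\subset G^r_d(C)$ be the union of the sets $P_d(C,D)$ over all effective divisors $D$ of degree $e$.
\end{definition}

To use Theorem \ref{thm:compare} over most of $\Mc_g$, we need the following bound.

\begin{theorem}[Petri's Condition in Families]\label{thm:petri}
Let $a\ge 1$, $g\ge 3a+2$ and $e\ge 0$. Then, for all curves $C$ outside a closed subset of $\Mc_g$ of codimension greater than $a$,
\[
\dim P^e_d(C)<\rho-\frac{\nu}{2}+6na+\frac{(n+2)e}{2}.
\]
\end{theorem}

\begin{proof}
We first prove a bound on a Petri curve which allows an arbitrary twist $D$. We then show that every subvariety of small codimension in $\Mc_g$ degenerates to a curve with a large Petri component. Finally, we absorb the other component into the twist.

\subsubsection*{1. Twisting on a Petri Curve}
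\begin{lemma}\label{lemma:twisted}
Let $X$ be a Petri curve of genus $\gamma\ge 2$, and let $D$ be any effective divisor on $X$ of degree $k\ge 1$. Then
\[
\dim P_d(X,D)<\rho(\gamma,d)-\frac{\nu(\gamma,d)-kn}{2}.
\]
\end{lemma}
\begin{proof}
The scheme $G=G^r_d(X)$ is smooth and projective, of pure dimension $\rho(\gamma,d)$. Put $G'=G^r_{d-k}(X)+D$. At a point $V'+D$ of $G'$, the multiplication map defining $P_d(X,D)$ is the untwisted multiplication map of $V'$, followed by the inclusion $H^0(K)\subset H^0(K(D))$. It is injective because $X$ is Petri. So $P_d(X,D)$ is disjoint from $G'$.

A component of $P_d(X,D)$ of codimension $b$ therefore gives a non-zero class in $H^{2b}(G;\Qb)$ which restricts to zero on $G'$. By Corollary \ref{cor:basediv}, restriction to $G'$ is injective in degrees at most $\nu(\gamma,d)-kn$. Hence $2b>\nu(\gamma,d)-kn$.
\end{proof}

\subsubsection*{2. Finding a Degeneration}
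We detect subvarieties of $\Mc_g$ with the class $\lambda_g\lambda_{g-1}$, whose use for integrating over $\Mc_g$ goes back to Faber \cite{Fab}. Here the $\lambda_i$ are the Chern classes of the Hodge bundle on $\oMc_g$.

\begin{lemma}\label{lemma:class}
Let $Z\subset\Mc_g$ be an irreducible closed substack of codimension $b\le g-3$. Then its class in $H^{2b}(\Mc_g;\Qb)$ is non-zero.
\end{lemma}
\begin{proof}
The kernel of $H^*(\oMc_g;\Qb)\to H^*(\Mc_g;\Qb)$ is spanned by pushforwards from the normalizations of the boundary divisors \cite[Corollaire 8.2.8]{Del}. The class $\lambda_g\lambda_{g-1}$ vanishes on each of these \cite{Fab}. So it suffices to prove that
\begin{equation}\label{eq:positive}
\int_{\overline Z}\lambda_g\lambda_{g-1}\lambda_1^{g-2-b}>0.
\end{equation}

For a polarized variation of Hodge structure with unipotent monodromy along a normal crossings divisor, the Chern numbers of the canonically extended Hodge bundles are the integrals of the Chern forms of the Hodge metric over the open part; see \cite[Corollary 5.23]{CKS} and \cite[\S 5]{Kol}. We apply this on a resolution of a finite cover of $\overline Z$. It shows that \eqref{eq:positive} is the integral of $c_g\wedge c_{g-1}\wedge c_1^{g-2-b}$ over the smooth locus of $Z$, where the $c_i$ are the Chern forms.

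Fix a smooth point $C$ of $Z$ and an orthonormal basis $\omega_1,\ldots,\omega_g$ of $H^0(K)$. We regard quadratic differentials $\xi$ as $(1,0)$-forms on $\Mc_g$ at $C$, and write $\langle\xi\rangle=\sqrt{-1}\,\xi\wedge\bar\xi$. By Griffiths' curvature formula, $c_k$ is a positive multiple of the sum of the principal $k\times k$ minors of the matrix
\[
\Theta_{ij}=\sqrt{-1}\,\sum_l(\omega_i\omega_l)\wedge\overline{(\omega_j\omega_l)}.
\]
The minor indexed by a set $I$ is the average of $\bigwedge_{i\in I}\langle\omega_i\eta\rangle$ over $\eta\in H^0(K)$ with the standard complex Gaussian measure. This is Wick's formula, in which the signs of the permutations arise from reordering $1$-forms. So $c_g\wedge c_{g-1}$ is a positive multiple of the average over $(\eta,\eta')$ of
\begin{equation}\label{eq:wick}
\sum_{|I|=g-1}\ \bigwedge_{i=1}^g\langle\omega_i\eta\rangle\wedge\bigwedge_{i\in I}\langle\omega_i\eta'\rangle.
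\end{equation}
In particular, our integrand is everywhere non-negative.

Since $b<g-2$, we may choose $C$ to be non-hyperelliptic. Then $c_1$ is positive definite at $C$, by Noether's theorem. Let $N^\vee\subset H^0(K^{\otimes 2})$ be the conormal space to $Z$, which has dimension $b$. Let $D$ be a general effective divisor of degree $g-2$. Then $N^\vee\cap H^0(K^{\otimes 2}(-D))=0$. By the general position theorem \cite[III.1]{ACGH}, $|K(-D)|$ is a pencil without base points. Let $\eta,\eta'$ be a basis of $H^0(K(-D))$. By the base-point-free pencil trick,
\[
\eta H^0(K)+\eta'H^0(K)\subset H^0(K^{\otimes 2}(-D))
\]
has dimension $2g-h^0(\Oc(D))=2g-1$. This space meets $N^\vee$ trivially. So, for some $I$, the $2g-1$ quadratic differentials in the corresponding term of \eqref{eq:wick} are linearly independent on the tangent space to $Z$. The same holds for all nearby $(\eta,\eta')$. The integrand is therefore positive at $C$, which proves \eqref{eq:positive}.
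\end{proof}

\begin{lemma}\label{lemma:degenerate}
Let $h=3a$, and let $(X,p)$ be any smooth pointed curve of genus $g-h$. If $Z\subset\Mc_g$ is irreducible and closed of codimension $b\le a$, then $\overline Z$ contains a curve $X\cup_pY$, where $Y$ is smooth of genus $h$.
\end{lemma}
\begin{proof}
Let $\xi\colon\Mc_{h,1}\to\oMc_g$ be the map which attaches $X$. The bundle of non-zero tangent vectors over $\Mc_{h,1}$ is a classifying space for the mapping class group $\Gamma_{h,1}$ of a surface with one boundary circle. On this bundle, smoothing the node gives a homotopy from $\xi$ to the stabilization map $B\Gamma_{h,1}\to B\Gamma_g\simeq\Mc_g\subset\oMc_g$.

By Harer stability, in the form given in \cite[\S 1.3]{RW}, the map $H_i(\Gamma_{h,1})\to H_i(\Gamma_g)$ is onto for $3i\le 2h$. This range includes $i=2b$. Since $b\le a\le g-3$, Lemma \ref{lemma:class} gives $\xi^*[\overline Z]\ne 0$. So $\overline Z$ meets the image of $\xi$.
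\end{proof}

\subsubsection*{3. Passing to the Limit}
Let $\delta$ be the right-hand side of the inequality in the theorem. The sets $P_d^e(C)$ are the fibers of a proper map to $\Mc_g$, so the locus where $\dim P^e_d(C)\ge\delta$ is closed. Suppose that it has a component $Z$ of codimension at most $a$. We apply Lemma \ref{lemma:degenerate} with a Petri curve $X$. This gives a family $\Cc\to\Delta$ over a smooth pointed curve, whose special fiber is $C_0=X\cup_pY$ and whose other fibers lie in $Z$. After an \'etale base change, we may assume that the family has a section through $X\setminus\{p\}$.

Because $C_0$ is of compact type, there is a proper relative Picard scheme $\Pic^{(d,0)}\to\Delta$. It parametrizes line bundles of degree $d$ which, on $C_0$, have degree $d$ on $X$ and degree $0$ on $Y$. Let $G\to\Delta$ be the proper scheme of pairs $(L,V)$, where $L\in\Pic^{(d,0)}$ and $V\subset H^0(L)$ has dimension $n$.

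If $\Cc$ has local equation $xy=t^m$ at the node, then $mY$ is a Cartier divisor. The line bundle
\[
\omega':=\omega_{\Cc/\Delta}\big((2h-1)mY\big)
\]
is canonical on the smooth fibers, has degree $0$ on $Y$, and restricts to $K_X(2hp)$ on $X$. Consider the triples $(L,V,A)\in G\times_\Delta\Pic^{(e,0)}$ such that $H^0(A)\ne 0$ and
\[
V\otimes H^0(\omega'\otimes A\otimes L^{-1})\to H^0(\omega'\otimes A)
\]
has a non-zero kernel. By semicontinuity, they form a closed set. Its image $P\subset G$ is proper over $\Delta$, and its fiber over a smooth curve $C$ is $P^e_d(C)$. Hence the special fiber satisfies $\dim P_0\ge\delta$.

If a line bundle on $C_0$ has degree $0$ on $Y$, then its sections are determined by their restrictions to $X$. Applied to $L$, this shows that restriction gives a morphism $P_0\to G^r_d(X)$. It also shows that each fiber of this morphism injects into $\Pic^0(Y)$, and so has dimension at most $h$. Applied to $A$, it shows that $A|_X\cong\Oc(D)$ for an effective divisor $D$ of degree $e$. Applied to both $L$ and $\omega'\otimes A\otimes L^{-1}$, it shows that a non-zero element of the kernel remains non-zero on $X$. Thus the image of $P_0$ lies in
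\[
\bigcup_{D\in\Sym^eX}P_d(X,D+2hp).
\]
By Lemma \ref{lemma:twisted} and \eqref{eq:shift},
\[
\dim P_0<h+e+(\rho+rh)-\frac{\nu-n(e+2h)}{2}=\rho-\frac{\nu}{2}+2nh+\frac{(n+2)e}{2}=\delta.
\]
This contradiction proves Theorem \ref{thm:petri}.
\end{proof}

\section{Stable Homology of Curves in Projective Space}\label{sec:stable}

We now recall the topological input, and then combine it with the previous two sections.

\subsubsection*{Review of Surfaces in a Background Space}
Let $\Sigma_g$ be a closed oriented surface of genus $g$, and form the homotopy quotient
\[
\Sc_{g,d}:=\Map_d(\Sigma_g,\Pb^r)/\!\!/\Diff^+(\Sigma_g).
\]
Let $\MTSO(2)$ be the Thom spectrum of the negative of the universal oriented $2$-plane bundle, and let $\Omega^\infty_0$ denote the base component of an infinite loop space. We use the following extension of the Madsen--Weiss theorem.

\begin{theorem}[{\cite{MW}, \cite{CM}, \cite[\S\S 1.3, 1.5]{RW}}]\label{thm:CM}
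The Pontryagin--Thom map, translated to the base component,
\[
\Sc_{g,d}\to\Omega^\infty_0(\MTSO(2)\wedge\Pb^r_+),
\]
is an isomorphism on integral homology in degrees $i$ with $3i\le 2g-3$. The rational cohomology of the target is a polynomial ring on classes $\kappa_{i,j}$ of degree $2(i+j-1)$, where $i\ge 0$, $0\le j\le r$ and $i+j\ge 2$. These classes pull back to the corresponding fiber integrals.
\end{theorem}

Let $\Cc\to\Tc_g$ be the universal curve over Teichm\"uller space. The stack $\Rc^r_{g,d}$ is the quotient of the manifold $\Rc(\Cc/\Tc_g)$ by the mapping class group $\Gamma_g$, and its homology is by definition that of the homotopy quotient. Since $\Mc_g\simeq B\Diff^+(\Sigma_g)$, we also have
\[
\Map_d(\Cc/\Tc_g,\Pb^r)/\!\!/\Gamma_g\simeq\Sc_{g,d}.
\]
We thus obtain a map $\Rc^r_{g,d}\to\Sc_{g,d}$. The map $\alpha$ is its composite with the Pontryagin--Thom map.

\subsubsection*{Proof of Theorem \ref{thm:main}}
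For part (1), the hypothesis on $\nu$ can be written as
\begin{equation}\label{eq:hyp}
\frac{\nu}{2}-6na\ge(n+3)a.
\end{equation}
Apply Theorem \ref{thm:petri} with $e=0$ in each of the degrees $d-k$, for $0\le k\le d$, and also with $e=2$ in degree $d$. This gives an open substack $U\subset\Mc_g$, with complement of codimension at least $a+1$, on which all of these bounds hold. For $C\in U$, the $k$-th term of \eqref{eq:bad} has dimension less than
\[
(\rho-kn)-\frac{\nu-kn}{2}+6na+k\le\rho-\frac{\nu}{2}+6na\le\rho-(n+3)a.
\]
Here we used \eqref{eq:shift}, \eqref{eq:hyp} and $n\ge 2$.

Let $B\subset\Tc_g$ be the preimage of $U$. Theorem \ref{thm:compare} applies over $B$ with $c=2a+2$ and $N=2a+1$. Both $\Rc(\Cc/\Tc_g)$ and $\Map_d(\Cc/\Tc_g,\Pb^r)$ receive $(2a+1)$-connected maps from their restrictions to $B$. This is because $\Tc_g\setminus B$ has complex codimension at least $a+1$, the first space is smooth over $\Tc_g$, and the second is a fiber bundle. Hence, over every field,
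\[
H_i\big(\Map_d(\Cc/\Tc_g,\Pb^r),\Rc(\Cc/\Tc_g)\big)=0\qquad\text{for }i\le 2a+1.
\]

This vanishing passes to the homotopy quotients by $\Gamma_g$. Both quotients have finitely generated homology groups. For $\Rc^r_{g,d}$, this holds because it is a Deligne--Mumford stack of finite type. For $\Sc_{g,d}$, it holds because the mapping space has finitely generated homology groups and $\Gamma_g$ is of type $FP_\infty$. Therefore
\[
H_i(\Sc_{g,d},\Rc^r_{g,d};\Zb)=0\qquad\text{for }i\le 2a+1.
\]
Since $6a\le 2g-3$, part (1) follows from Theorem \ref{thm:CM}.

For part (2), we may assume that $r\ge 3$. We bound the codimension of the locus of non-embeddings in the smooth stack $\Rc^r_{g,d}$. The locus lying over $\Mc_g\setminus U$ has codimension at least $a+1$. For $C\in U$, the set $P^2_d(C)$ has dimension less than
\[
\rho-(n+3)a+n+2\le\rho-a.
\]
So the maps whose linear series lie in this set also form a locus of codimension at least $a+1$.

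Every remaining map satisfies $H^1(f^*T_{\Pb^r}(-D))=0$ for all effective divisors $D$ of degree $2$. At such a map, restriction $\Hom(C,\Pb^r)\to\Hom(D,\Pb^r)$ is a submersion. The constant maps have codimension $r$ in $\Hom(D,\Pb^r)$, and $f$ fails to be an embedding exactly when it is constant on some $D$. As $D$ moves in a two-dimensional family, this happens in codimension at least $r-2$.

Thus the complement of $\Hc^r_{g,d}$ in $\Rc^r_{g,d}$ has codimension at least $\min(a+1,r-2)$. The inclusion is then an isomorphism on integral homology in degrees at most $\min(2a,2r-6)$, and part (2) follows from part (1).

For part (3), regularity implies that $\pi_*f^*T_{\Pb^r}$ is a vector bundle on $\Rc^r_{g,d}$ and that $R^1\pi_*f^*T_{\Pb^r}=0$. By Riemann--Roch, its rank is $nd-r(g-1)=\rho+n^2-1$. The zero set of a non-zero vector field on $\Pb^r$ is a finite union of proper linear subspaces, so it contains no nondegenerate irreducible curve. Hence $H^0(\Pb^r,T_{\Pb^r})$ spans a trivial subbundle of rank $n^2-1$, and
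\[
c_{\rho+1}(\pi_*f^*T_{\Pb^r})=0.
\]

Grothendieck--Riemann--Roch expresses each $\ch_k(\pi_*f^*T_{\Pb^r})$, for $k\ge 1$, as a linear form in the classes $\kappa_{i,j}$ of degree $2k$. In particular,
\[
\ch_1=\frac{n}{2}(\kappa_{0,2}-\kappa_{1,1})+\frac{r}{12}\kappa_{2,0}.
\]
So $c_{\rho+1}$ is the pullback along $\alpha$ of a polynomial in the $\kappa_{i,j}$. Modulo the generators of degree greater than $2$, this polynomial is $\ch_1^{\rho+1}/(\rho+1)!$, so it is non-zero. Thus $\alpha^*$ has a non-zero kernel in degree $2\rho+2$.

The same argument applies to the Hodge bundle, which has rank $g$ and $\ch_1=\kappa_{2,0}/12$. It gives a non-zero kernel in degree $2g+2$. This proves part (3). The final assertion of the theorem follows from parts (1) and (3), since $\nu\ge\min(g,\rho)-r^2$. \qed

\end{document}
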